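\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Cinf}{\mathbb{C}_\infty}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\FP}{\mathfrak{P}}
\let\phi\varphi

\begin{document}

\title{A short proof of the Andr\'e-Oort conjecture\\ for Drinfeld modular varieties}
\author{Claude}
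\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Breuer conjectured that an irreducible subvariety of a Drinfeld modular variety is special exactly when its complex multiplication (CM) points are Zariski-dense. He treated curves, and sets of CM points with prescribed behaviour at one prime. Hubschmid later treated CM points with separable CM fields. We give a single short argument which proves the conjecture in all cases. It needs no monodromy theorem, no class number estimate and no compactification.
\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification: 11G09, 14G35.}

\section{Introduction}

\subsection{The Andr\'e-Oort conjecture}

According to the Andr\'e-Oort conjecture, the Zariski closure of a set of special points in a Shimura variety is a finite union of special subvarieties. Three lines of attack are relevant here.

{\bf (A)} Cusps. Andr\'e \cite{Andre} settled the product of two modular curves by studying Galois conjugates of special points which lie very near a cusp.

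{\bf (B)} Hecke correspondences. Edixhoven \cite{Ed98} played large Galois orbits against B\'ezout's theorem to show that a curve with many special points lies in one of its Hecke translates. In higher dimension one intersects repeatedly, and enlarges special subvarieties step by step. This was carried out under the Generalised Riemann Hypothesis in \cite{Ed05,KY}.

{\bf (C)} Point counting. The method of Pila and Zannier has led to an unconditional proof for all Shimura varieties \cite{PST}.

\subsection{Characteristic $p$}

Breuer \cite{Breuer} formulated the analogous conjecture for the moduli spaces of Drinfeld modules of rank $r$. His two main theorems concern curves, and CM points satisfying conditions at a fixed prime (see Corollary \ref{BreuerThms}). Hubschmid \cite{Hub} proved the conjecture when all the CM fields are separable, and explained why his method stops there. Binyamini, Novikov and Saettone \cite{BNS1,BNS2} have recently adapted (C) to products of Drinfeld modular curves.

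Both \cite{Breuer} and \cite{Hub} follow (B). To show that a Hecke-stable subvariety is special, both use the openness of monodromy groups \cite{BP}, which rests on Pink's open image theorem \cite{Pink97}. They also need lower bounds for Galois orbits, the effective \v{C}ebotarev theorem, and a theory of degrees, taken from modular polynomials \cite{BR} or from the Satake compactification \cite{Pink13}.

We prove the whole conjecture (Theorem \ref{Main}) without these tools. Apart from textbook algebraic and rigid geometry, we use the analytic uniformisation of the moduli spaces, their irreducibility over the base field, and Weil's bound for the number of points on a curve. As far as we know, the general inseparable case is new.

The idea is to combine (A) with (B). Suppose that a Galois-stable subvariety $X$ contains a CM point with no small extra endomorphism. Some conjugate of this point has a lattice containing one vector which is much shorter than all vectors independent of it, and many sublattices of prime index give further conjugates. By B\'ezout's theorem we find $Y\subset X$ of small degree, and an analytic branch of $Y$ which all the corresponding isogenies send into $Y$. There are more isogenies than available branches, so two of them have the same image. Because of the short vector, this forces the branch to be invariant under a matrix $\diag(\lambda,1,\ldots,1)$ of infinite order. Hence $X$ contains all lattices obtained by moving one basis vector freely, and a direct computation shows that these are Zariski-dense. If there are small extra endomorphisms, we run the same argument over the field they generate.

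The repeated intersection and the induction on special subvarieties come from \cite{Ed05,KY,Hub}. The reduction to $\BF_q[T]$ and the use of residual primes come from \cite{Breuer}. The counting of branches, which takes the place of monodromy, seems to be new.

\subsection{Layout}

Section \ref{DMV} recalls what we need about moduli spaces, and Section \ref{Special} defines special subvarieties and states the results. Sections \ref{Analytic}, \ref{Equations} and \ref{Cusp} provide the analytic, algebraic and arithmetic ingredients, and are independent of each other. They are put together in Section \ref{Proofs}.

\subsection{Notation and conventions}

Varieties are identified with their sets of $\Cinf$-points, and subvarieties are closed. For rigid geometry we refer to \cite{BGR,FvdP}.
\begin{itemize}
\item $K$ is a global function field with constant field $\BF_q$ and a chosen place $\infty$. The ring of functions with no pole outside $\infty$ is $A$.
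\item $K_\infty$ is the completion at $\infty$, and $\Cinf$ is its completed algebraic closure.
\item $M_A^r(\CK)$ is the Drinfeld modular variety over $\Cinf$ of rank $r$ and level $\CK$, an open subgroup of $\GL_r(\hat A)$. For $\CK=\GL_r(\hat A)$ we write $M_A^r(1)$.
\item An {\em imaginary field} is a finite extension $E\subset\Cinf$ of $K$, separable or not, with a single place above $\infty$. Its completion there is $E_\infty=E\otimes_KK_\infty$.
\end{itemize}
General $A$ occurs only in Definition \ref{SpecialDef}, Theorem \ref{Main}, Corollary \ref{BreuerThms} and \S\ref{Final}. {\em Everywhere else $A=\BF_q[T]$}, with $|T|=q$ and $\deg a:=\log_q|a|$ for $a\in\Cinf$.

\section{Drinfeld modular varieties}\label{DMV}

\subsection{Lattices}

Let $M\subset\BA^r$ be the set of $(g_1,\ldots,g_r)$ with $g_r\neq0$. We identify such a point with the Drinfeld module $\phi_T=T+g_1\tau+\cdots+g_r\tau^r$, where $\tau(z)=z^q$. We also identify it with the rank $r$ lattice $\Lambda\subset\Cinf$ whose exponential function satisfies
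\begin{equation}\label{FE}
e_\Lambda(Tz)=\phi_T(e_\Lambda(z)).
\end{equation}
We have $g_i(a\Lambda)=a^{1-q^i}g_i(\Lambda)$ for $a\in\Cinf^\times$, and the quotient of $M$ by this scaling is $M_A^r(1)$. A {\em cone} is a subvariety of $M$ stable under scaling. It is an {\em $E$-cone} if it is also stable under the group $\Aut(\Cinf/E)$ of all field automorphisms over $E$, acting on the coordinates $g_i$.

Every lattice has an $A$-basis $b_1,\ldots,b_r$ with $|\sum x_ib_i|=\max|x_ib_i|$ for all $x_i\in K_\infty$ \cite[(1.8)]{Gek}. The numbers $|b_i|$, in increasing order, are its {\em successive minima}. They classify the lattice up to $A$-linear isometry.

Let $V$ be a $K$-vector space of dimension $r$. Let $\Psi(V)$ be the rigid space of injective $K_\infty$-linear maps $\eta:V\otimes_KK_\infty\to\Cinf$, on which $\GL(V)$ acts freely by $\eta\mapsto\eta\gamma$. A {\em lattice in $V$} is an $A$-submodule $L$ generated by a basis of $V$. It defines an analytic map
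\[
\pi_L:\Psi(V)\longrightarrow M,\qquad\eta\longmapsto\eta(L).
\]
The uniformisation theorem says that $\pi_L$ induces an isomorphism of rigid spaces from $\Psi(V)/\Aut(L)$ onto $M$; see \cite[\S6]{Drinfeld} and \cite[(2.2)]{Gek}. In particular $\pi_L$ is a local isomorphism.

\subsection{Extra endomorphisms}

Let $E$ be an imaginary field, $O$ the integral closure of $A$ in $E$, and suppose that $V$ is an $E$-vector space, of dimension $n=r/[E:K]$. Let $\Psi_E(V)\subset\Psi(V)$ consist of the $E$-linear maps. A choice of basis identifies it with the set of $E_\infty$-independent tuples in $\Cinf^n$. This is the cone over Drinfeld's period domain, so it is smooth and connected. Its proper closed analytic subsets therefore have empty interior. We put
\[
Z(E,L):=\text{the Zariski closure of $\pi_L(\Psi_E(V))$ in $M$},
\]
which is an irreducible cone.

\begin{Lem}\label{Torus}
Let $(\omega_1,\ldots,\omega_n)\in\Psi_E(V)$. No proper closed analytic subset of $\Psi_E(V)$ contains all the points $(u_1\omega_1,\ldots,u_n\omega_n)$ with $u_i\in K^\times$.
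\end{Lem}

\begin{proof}
In a small closed polydisc about $(\omega_1,\ldots,\omega_n)$ these points form a product of infinite sets. A convergent power series vanishing on such a product is zero, as one sees one variable at a time.
\end{proof}

Two lattices $L,L'$ in $V$ lie in the same {\em $E$-genus} if, for every prime $\Fp$ of $A$, some $E\otimes_KK_\Fp$-linear automorphism of $V\otimes_KK_\Fp$ takes the completion $L_\Fp$ to $L'_\Fp$. The next statement is standard (compare \cite{Hub}); for $n=1$ it is the theory of complex multiplication.

\begin{Prop}\label{Galois}
The conjugates of $Z(E,L)$ under $\Aut(\Cinf/E)$ are finite in number. They are the cones $Z(E,L')$ with $L'$ in the $E$-genus of $L$.
\end{Prop}

\begin{proof}
Choose a non-constant $N\in A$ with $NOL\subset L$. The moduli space $\CM$ of rank $n$ Drinfeld $O$-modules with level $N$ structure is irreducible over $E$ \cite[\S1]{Pink13}. So $\Aut(\Cinf/E)$ permutes its finitely many geometric components transitively. In the ad\`elic description (loc.\ cit.), its points are classes $[\eta,\xi]$, with $\eta\in\Psi_E(V)$ and $\xi$ a finite ad\`elic point of $\GL_E(V)$. The lattice of $[\eta,\xi]$ is $\eta(V\cap\xi\widehat{OL})$, and the components are obtained by fixing $\xi$.

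The level structure singles out the $A$-submodule $N^{-1}L/OL$ of the $N$-torsion. Dividing by it is a map $\CM\to M_A^r(1)$ which commutes with $\Aut(\Cinf/E)$ and sends $[\eta,\xi]$ to the class of $\eta(V\cap\xi\hat L)$. The lattices $V\cap\xi\hat L$ make up the $E$-genus of $L$.
\end{proof}

\section{Special subvarieties}\label{Special}

\subsection{Special subvarieties and their heights}

\begin{Def}\label{SpecialDef}
Let $A$ be arbitrary. A subvariety of $M_A^r(1)$ is {\em special} if it is the Zariski closure of the set of classes of the lattices $\eta(L)$, $\eta\in\Psi_E(V)$, for some imaginary field $E$ and some rank $r$ $A$-lattice $L$ in an $E$-vector space $V=KL$. An irreducible subvariety of $M_A^r(\CK)$ is {\em special} if its image in $M_A^r(1)$ is.
\end{Def}

This is the definition of \cite[\S3.3]{Breuer} written in terms of lattices. Indeed, if $L$ is an $O$-module we get a component of the locus of Drinfeld $O$-modules, and passing to a component of a Hecke translate means replacing $L$ by an arbitrary lattice in $V$. The CM points are the case $[E:K]=r$.

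Given $(E,L)$, let $R=\{a\in E\mid aL\subset L\}$. This is an order in $O$ which depends only on the $E$-genus of $L$. Let $E^{[t]}$ be the field generated over $K$ by the elements of $R$ of degree at most $t$. As a substitute for the CM height of \cite{Breuer} we use
\[
h(E,L):=\min\{t\geq0\mid E^{[t]}=E\}.
\]

\begin{Lem}\label{Height}
Write $h=h(E,L)$.
\begin{enumerate}
\item The genus $g_E$ of the function field $E$ is at most $r^2h+r$, and $fO\subset R$ for some non-zero $f\in A$ with $\deg f\leq r^2h+r$.
\item Only finitely many cones $Z(E,L)$ arise from pairs with $h$ below a given bound.
\end{enumerate}
\end{Lem}

\begin{proof}
{\bf (1)} Let $e=[E:K]$, and let $\BF_{q^\kappa}$ be the constant field of $E$. Products of fewer than $e$ generators span $E$, so $R$ contains a $K$-basis of $E$ of degree at most $rh$. Let $t$ be a large integer. The elements of degree at most $t$ form an $\BF_q$-space of dimension at least $e(t-rh)$ in $R$, and of dimension $et+\kappa(1-g_E)$ in $O$, by Riemann-Roch. Hence $\dim_{\BF_q}(O/R)+\kappa g_E\leq erh+\kappa$. Take for $f$ the characteristic polynomial of $T$ on $O/R$.

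{\bf (2)} All conjugates over $K$ of an element of $R$ have the same absolute value. So the generators of $E$ have finitely many possible minimal polynomials, and there are finitely many $E$. For each of them, the projective $O$-module $OL$ lies in one of finitely many isomorphism classes, and $fOL\subset L\subset OL$ with $\deg f$ bounded.
\end{proof}

\subsection{The Andr\'e-Oort conjecture for Drinfeld modular varieties}

\begin{Thm}\label{Main}
Let $A$, $r$ and $\CK$ be arbitrary. An irreducible subvariety $X\subset M_A^r(\CK)$ is special if and only if its CM points are Zariski-dense in it.
\end{Thm}

The two main theorems of \cite[\S3.4]{Breuer} are particular cases. As there, a prime $\Fp$ of $A$ is called {\em residual} in $E$ if some prime of $E$ above $\Fp$ has residue field $A/\Fp$.

\begin{Cor}\label{BreuerThms}
Let $X\subset M_A^r(\CK)$ be an irreducible subvariety.
\begin{enumerate}
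\item Let $\Sigma$ be a Zariski-dense set of CM points of $X$. If some prime $\Fp$ is residual in all their CM fields and some power of $\Fp$ divides none of their conductors, or if $\Sigma$ lies in one Hecke orbit, then $X$ is special.
\item If $X$ is a curve, then it is special exactly when it has infinitely many CM points.
\end{enumerate}
\end{Cor}

We deduce Theorem \ref{Main} from a quantitative statement for $A=\BF_q[T]$. For a locally closed subset $X$ of an affine space, let $\Deg X$ be the sum of the degrees of the closures of its irreducible components.

\begin{Thm}\label{Enlarge}
There is a constant $c=c(q,r)>0$ with the following property. Let $X\subset M$ be a $K$-cone containing $Z(E,L)$, and suppose that $h(E,L)>c(1+\log_q\Deg X)$. Then $X$ contains $Z(F,L)$ for some field $F$ with $K\subset F\subsetneq E$.
\end{Thm}

\section{Analytic theory}\label{Analytic}

\subsection{Density of lines}

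The first proposition says that moving one basis vector already gives a Zariski-dense set. It is an elementary relative of the density of expanding horospheres, and of the approximation of lattices by lattices with cyclic quotient \cite{PS}.

\begin{Prop}\label{Line}
Let $F$ be an imaginary field, $L$ a lattice in $V=F^n$, and $(\omega_1,\ldots,\omega_n)\in\Psi_F(V)$. Let $\lambda\in F$ have absolute value $1$ and infinite order. If a cone $X$ contains $\pi_L(\lambda^k\omega_1,\omega_2,\ldots,\omega_n)$ for all $k\geq0$, then $X\supset Z(F,L)$.
\end{Prop}

\begin{proof}
The orbit of $L$ under $\GL_n(A)\subset\GL_n(F)$ is finite, since $L$ lies between two multiples of an invariant lattice. Let $W\subset\Psi_F(V)$ be the union of the preimages of $X$ under the maps $\pi_{L'}$, for $L'$ in this orbit. It is a closed analytic subset, stable under $\GL_n(A)$ and under scaling.

Put $H=F_\infty\omega_2+\cdots+F_\infty\omega_n$. The set $\Cinf\smallsetminus H$ is the complement of a compact subset of the projective line, so it is a connected rigid curve. The points $\lambda^k\omega_1$ are distinct and accumulate in it. By the identity theorem,
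\[
(t,\omega_2,\ldots,\omega_n)\in W\qquad\text{for all $t\notin H$.}
\]
Given non-zero $a_1,\ldots,a_n\in A$, define
\[
t_1=\omega_1/a_1,\qquad t_i=(\omega_i+t_{i-1})/a_i\quad(2\leq i\leq n).
\]
Then $t_n\notin H$. The relations $a_it_i=\omega_i+t_{i-1}$ show that $(t_1,\ldots,t_n)$ and $(t_n,\omega_2,\ldots,\omega_n)$ are bases of the same $A$-module. Hence $(t_1,\ldots,t_n)\in W$.

Now replace every $a_i$ by $T^ka_i$, scale the resulting point by $T^k$, and let $k\to\infty$. In the limit we obtain $(\omega_1/a_1,\ldots,\omega_n/a_n)\in W$. Up to scaling, these are all the points of Lemma \ref{Torus}, so $W=\Psi_F(V)$. Since $\Psi_F(V)$ is irreducible, $Z(F,L')\subset X$ for one $L'$ in the orbit, and $Z(F,L')=Z(F,L)$.
\end{proof}

\subsection{Counting branches}\label{BranchSect}

Fix $\omega\in\Psi(V)$, and give $V\otimes_KK_\infty$ the norm $\|u\|=|\omega(u)|$. Let
\[
B=\{\eta\in\Psi(V)\mid |\eta(u)|=\|u\|\text{ for all $u$}\}.
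\]
This is an affinoid neighbourhood of $\omega$, because by compactness of the projective space over $K_\infty$ finitely many $u$ suffice. Every isometry $\gamma\in\GL(V)$ preserves $B$.

\begin{Lem}\label{Newton}
Let $L$ be a lattice in $V$, and $G$ its finite group of isometries. There are $\rho_1,\ldots,\rho_r\in|\Cinf^\times|$ and a set of indices $J\ni r$ such that $\pi_L$ identifies $B/G$ with the affinoid
\[
U=\{(g_1,\ldots,g_r)\mid |g_i|\leq\rho_i\text{ for all $i$, with equality for $i\in J$}\}.
\]
\end{Lem}

\begin{proof}
We use the familiar link between successive minima and Newton polygons (compare \cite[\S2]{Gek}). The set $\pi_L(B)$ consists of the lattices $\Lambda$ isometric to $L$. If $\Lambda$ has $N(\rho)$ elements of absolute value at most $\rho$, then it has $\log_q(N(\rho)/N(\rho/q))$ successive minima which are at most $\rho$. So the isometry class of $\Lambda$ and the Newton polygon of $e_\Lambda$ determine each other.

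The Newton polygon of an entire function carries the same information as its maximum modulus $|\cdot|_\rho$ on the discs of radius $\rho$. Now $\rho\mapsto|e_\Lambda|_\rho$ is a bijection, equal to the identity for small $\rho$, and (\ref{FE}) gives
\[
|e_\Lambda|_{q\rho}=|\phi_T|_{\rho'}\qquad\text{with }\rho'=|e_\Lambda|_\rho.
\]
So the Newton polygons of $e_\Lambda$ and of $\phi_T$ also determine each other. Prescribing the latter defines a set $U$ as stated, where $J$ indexes the vertices.

Finally, $\pi_L^{-1}(U)$ is the union of the translates of $B$ under $\Aut(L)$. These are equal or disjoint, and the stabiliser of $B$ is $G$. Hence $U=B/G$ by the uniformisation theorem.
\end{proof}

We shall use B\'ezout's inequality $\Deg(X\cap X')\leq\Deg X\cdot\Deg X'$, and the fact that $\Deg$ does not increase on passing to the closure of a linear projection \cite[Theorem 1 and Lemma 2]{Heintz}.

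\begin{Prop}\label{Branches}
Let $Y\subset M$ be a subvariety and $\Xi\subset B$ an irreducible closed analytic subset, both of dimension $k$. Let $L_1,\ldots,L_s$ be mutually isometric lattices in $V$ such that $\pi_{L_i}(\Xi)\subset Y$ for all $i$. If $s>(r+1)\Deg Y$, then there are $i\neq j$ and an isometry $\gamma\in\GL(V)$ with $\gamma L_i=L_j$ and $\Xi\gamma=\Xi$.
\end{Prop}

\begin{proof}
Apply Lemma \ref{Newton} to $L=L_1$. We claim that $Y\cap U$ has at most $(r+1)\Deg Y$ irreducible analytic components of dimension $k$.

Rescale the coordinates so that all $\rho_i=1$, and add a coordinate $z$ subject to $z\prod_{i\in J}g_i=1$. Then $Y\cap U$ becomes the intersection of the closed unit polydisc with a subvariety $\tilde Y\subset\BA^{r+1}$, and $\Deg\tilde Y\leq(r+1)\Deg Y$. Noether normalisation gives a finite map from $Y\cap U$ to the unit polydisc of dimension $k$. This map can be taken linear: as the residue field is infinite, a linear change of variables suffices to make a power series distinguished in the usual proof \cite[6.1.2]{BGR}. Each component of dimension $k$ maps onto the polydisc, so a general fibre has at least as many points as there are such components. These points are isolated in a linear section of $\tilde Y$, and the claim follows from B\'ezout's inequality.

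Write $L_i=\gamma_iL$ with isometries $\gamma_i$. Since $B\to U$ is finite, each $\pi_L(\Xi\gamma_i)=\pi_{L_i}(\Xi)$ is one of the components just counted. So two of them coincide. As $\Xi$ is irreducible, this means that $\Xi\gamma_i=\Xi\gamma_j\delta$ for some $i\neq j$ and $\delta\in G$. Take $\gamma=\gamma_j\delta\gamma_i^{-1}$.
\end{proof}

\section{Modular equations for $A=\BF_q[T]$}\label{Equations}

\subsection{Hecke correspondences}

For an integer $d\geq0$, let $H_d\subset M\times M$ be the set of pairs $(\Lambda,\Lambda')$ such that $\Lambda'\subset\Lambda$ with index at most $q^d$. For $a\in\Cinf^\times$, let $S_a=\{\Lambda\in M\mid a\Lambda\subset\Lambda\}$.

\begin{Lem}\label{Hecke}
The set $H_d$ is cut out by equations over $K$, and $\Deg H_d\leq q^{r(d+r)}$. If $m\geq0$ is an integer and $\deg a\leq m$, then $S_a$ is a $K(a)$-cone with $\Deg S_a\leq q^{r^2(m+1)}$.
\end{Lem}

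\begin{proof}
Let $w=\sum_{k\geq0}w_k\tau^k$ be the formal series with $e_\Lambda=w\circ e_{\Lambda'}$, so that $w_0=1$. The pair $(\Lambda,\Lambda')$ lies in $H_d$ if and only if $w_k=0$ for all $k>d$. By (\ref{FE}) we have $w\phi'_T=\phi_Tw$, that is,
\[
(T^{q^k}-T)\,w_k=\sum_{i=1}^{\min(r,k)}\Big(g_i\,w_{k-i}^{q^i}-w_{k-i}\,(g'_i)^{q^{k-i}}\Big).
\]
By induction, $w_k$ is a polynomial over $K$ of degree less than $q^k$ in the $g_i$ and $g'_i$. The recursion also shows that the $r$ equations $w_{d+1}=\cdots=w_{d+r}=0$ define $H_d$.

If $a\Lambda\subset\Lambda$, then the index is $|a|^r$. So $S_a$ is defined by the linear substitution $g_i'=a^{1-q^i}g_i$ in the equations of $H_{rm}$. Both bounds now follow from B\'ezout's inequality.
\end{proof}

\subsection{Intersections}

\begin{Prop}\label{Cut}
Let $Y_0$ be an $E$-cone containing $Z=Z(E,L)$, and let $d_0$ be a positive multiple of $r$ with $\Deg Y_0\leq q^{d_0/2}$. Then there are a multiple $d$ of $r$ with $d_0\leq d\leq(6r)^rd_0$, an equidimensional $E$-cone $Y$ with $Z\subset Y\subset Y_0$, and a subvariety $Y'\subset M$ not containing $Z$, such that:
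\begin{enumerate}
\item $\Deg Y\leq q^{d/2}$;
\item every irreducible component of $H_d\cap(Y\times M)$ which meets $(M\smallsetminus Y')\times Y$ lies in $Y\times Y$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $d=d_0$. Choose a component of $Y_0$ containing $Z$, and let $Y$ be the union of its conjugates over $E$. Let $W$ be the union of those components of $H_d\cap(Y\times M)$ which do not lie in $M\times Y$. Let $Y'$ be the closure of the first projection of $W\cap(M\times Y)$. Then (1) and (2) hold, and we are done unless $Z\subset Y'$.

By construction $Y'\subset Y$ is an $E$-cone. The first projection of $H_d$ has finite fibres, so $\dim Y'<\dim Y$. Moreover
\[
\Deg Y'\leq\Deg H_d\cdot(\Deg Y)^2\leq q^{r(d+r)+d}\leq q^{3rd}.
\]
So if $Z\subset Y'$, we start again with $(Y',6rd)$ in place of $(Y_0,d_0)$. This can happen at most $r$ times.
\end{proof}

\section{Galois conjugates near a cusp}\label{Cusp}

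In this section we fix $(E,L)$, take $f$ as in Lemma \ref{Height}, and let $\nu$ be the number of primes of $A$ dividing $f$. Call a prime of $A$ {\em good} if it is residual in $E$ and does not divide $f$.

\begin{Lem}\label{Primes}
Let $d$ be a positive multiple of $r$. The number of good primes of degree $d$ is at least $q^d/(rd)-(2g_E+\deg f+3)q^{d/2}$.
\end{Lem}

\begin{proof}
The constant field of $E$ embeds in $\BF_{q^d}$. By Weil's bound \cite[Chapter 5]{Stich}, the curve of $E$ has at least $q^d+1-2g_Eq^{d/2}$ points over $\BF_{q^d}$. The function $T$ takes each value at most $r$ times on them. Discard the value $\infty$, the roots of $f$, and the at most $2q^{d/2}$ values which do not generate $\BF_{q^d}$ over $\BF_q$. Every remaining value is a root of a good prime of degree $d$.
\end{proof}

The next proposition provides the short vector. If $L=R$ one can simply take $L'=R$ and $v=1$. In general we choose $v$ by counting congruence classes.

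\begin{Prop}\label{Short}
There is a constant $c_1=c_1(q,r)$ with the following property. For every $D\geq\nu+c_1$ there are a lattice $L'$ in the $E$-genus of $L$ and a non-zero $v\in L'$ such that:
\begin{enumerate}
\item if $a\in E$ satisfies $av\in L'$ and $\deg a\leq D$, then $a\in E^{[(r+2)D]}$;
\item for every good prime $\Fp$, the $E$-genus of $L$ contains a lattice $L'(\Fp)\subset L'$ such that $L'/L'(\Fp)$ is isomorphic to $A/\Fp$ and generated by $v$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix a non-zero $b\in A$, depending only on $q$ and $r$, such that $|A/\Fp|^{1+\ord_\Fp b}\geq2r$ for all primes $\Fp$. Put $\beta=\deg b$, $c_1=(r+1)\beta+r$ and $F=E^{[(r+2)D]}$. For a prime $\FP$ of $O$ and $v\in L$, put $\ord_\FP v=\sup\{k\mid v\in\FP^kOL\}$. We look for a non-zero $v\in L$ such that
\begin{enumerate}
\item[(a)] $\ord_\FP v\leq\ord_\FP b$ for all $\FP$ dividing $f$;
\item[(b)] $av\notin L$ for all $a\in O\smallsetminus F$ with $\deg a\leq D+\beta$.
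\end{enumerate}
Both are congruence conditions, so each holds for a well-defined proportion of the elements of $L$.

The $v$ violating (a) at a given $\FP$ above $\Fp$ form a submodule of $L$. Its index is at least $|A/\Fp|^{1+\ord_\Fp b}\geq2r$, as we see from the multiples of an element $v_0\in L$ with $\ord_\FP v_0=0$. At most $r$ primes lie above $\Fp$, so at least half of all $v$ satisfy (a) above $\Fp$. By the Chinese remainder theorem, (a) holds for a proportion at least $2^{-\nu}$.

Let $a$ be as in (b), and let $q^k$ be the index of $L\cap a^{-1}L$ in $L$. The quotient is killed by some $t\in A$ of degree $k$. Then $ta\in R\smallsetminus F$, so $k+D+\beta>(r+2)D$. There are at most $q^{r(D+\beta+1)}$ such $a$, because the successive minima of $O$ are at least $1$. Hence (b) fails for a proportion less than
\[
q^{r(D+\beta+1)}\cdot q^{\beta-(r+1)D}=q^{c_1-D}\leq2^{-\nu}.
\]
So a suitable $v$ exists. Put $\Fa=\prod_{\FP\nmid f}\FP^{\ord_\FP v}$ and $L'=L\cap\Fa OL$. Then $L'_\Fp=L_\Fp$ for $\Fp\mid f$, and $L'_\Fp=\Fa L_\Fp$ for all other $\Fp$. Thus $L'$ lies in the $E$-genus of $L$, and it contains $v$.

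{\bf (1)} If $av\in L'$, then $ba\in O$ by (a) and the definition of $\Fa$. Since $bav\in L$, condition (b) gives $ba\in F$ whenever $\deg a\leq D$.

{\bf (2)} Choose $\FP$ above $\Fp$ with $O/\FP=A/\Fp$. The image of $v$ in $OL'/\FP OL'$ is non-zero, so some $O$-linear map $OL'\to O/\FP$ sends $v$ to $1$. Let $L'(\Fp)$ be its kernel on $L'$. The two lattices agree away from $\Fp$, and at $\Fp$ both are free $O\otimes_AA_\Fp$-modules of the same rank.
\end{proof}

\section{Proof of the main results}\label{Proofs}

\subsection{Enlarging a special subvariety}

\begin{proof}[Proof of Theorem \ref{Enlarge}]
Write $h=h(E,L)$. Implied constants depend only on $q$ and $r$.

\medskip\noindent{\bf Step 1: the field $F$.}
Let $N=6r^3(r+2)(6r)^r$ and $m_i=N^i\lfloor h/N^{r+1}\rfloor$ for $0\leq i\leq r$. The fields $E^{[m_i]}$ form a chain of $r+1$ proper subfields of $E$, so two consecutive ones agree. This gives an integer $m$ with
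\[
F:=E^{[m]}=E^{[Nm]}\neq E.
\]
Put $d_0=6r^3m$ and $D=(6r)^rd_0$, so that $(r+2)D=Nm$. If $c$ is large, then $h=O(m)$ and $m\geq1+\log_q\Deg X$. Also $D\geq\nu+c_1$, because a polynomial of degree $O(h)$ has $o(h)$ distinct prime factors.

We may replace $L$ by the lattice $L'$ of Proposition \ref{Short}. Indeed, the two lie in the same $E$-genus, hence in the same $F$-genus, so by Proposition \ref{Galois} neither hypothesis nor conclusion changes. We now have a vector $v\in L$ and sublattices $L(\Fp)\subset L$.

\medskip\noindent{\bf Step 2: the variety $Y$.}
The field $F$ is generated over $K$ by at most $r$ non-zero elements $a_i\in R$ of degree at most $m$. The $E$-cone $Y_0=X\cap\bigcap_iS_{a_i}$ contains $Z(E,L)$, and Lemma \ref{Hecke} gives
\[
\log_q\Deg Y_0\leq m+r^3(m+1)\leq d_0/2.
\]
Let $d$, $Y$ and $Y'$ be given by Proposition \ref{Cut}. Note that $d_0\leq d\leq D$.

\medskip\noindent{\bf Step 3: the branch $\Xi$.}
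Take a point of $\Psi_E(V)$, and multiply its values on an $E$-linear complement of $Ev$ by a high power of $T$. This makes all vectors of $L\smallsetminus Ev$ as long as we please. By Proposition \ref{Short}(1), we obtain $\omega\in\Psi_E(V)$ whose norm $\|u\|=|\omega(u)|$ satisfies
\begin{equation}\label{Gap}
u\in L,\quad\|u\|\leq q^D\|v\|\quad\Longrightarrow\quad u\in Fv.
\end{equation}
A small change of $\omega$ does not alter this norm. Since $Y'\not\supset Z(E,L)$, we may therefore assume that $\pi_L(\omega)\notin Y'$. Define $B$ as in \S\ref{BranchSect}, and let $\Xi$ be an irreducible component of $B\cap\pi_L^{-1}(Y)$ through $\omega$. Then $\dim\Xi=\dim Y$.

Every $\eta\in\Xi$ is $F$-linear. Indeed, $\eta(L)\in S_{a_i}$, so $a_i\eta=\eta\alpha$ for an endomorphism $\alpha$ of $L$ which multiplies norms by $|a_i|$. There are finitely many such $\alpha$, and $\Xi$ is irreducible, so one $\alpha$ serves for all $\eta$. Taking $\eta=\omega$ shows that $\alpha=a_i$.

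\medskip\noindent{\bf Step 4: a symmetry of $\Xi$.}
Let $\Fp$ be a good prime of degree $d$. The map $(\pi_L,\pi_{L(\Fp)})$ sends $\Xi$ into one component of $H_d\cap(Y\times M)$. We have $\pi_L(\omega)\notin Y'$, and $\pi_{L(\Fp)}(\omega)\in Z(E,L(\Fp))\subset Y$ by Proposition \ref{Galois}. So Proposition \ref{Cut}(2) gives
\[
\pi_{L(\Fp)}(\Xi)\subset Y.
\]
Since $\Fp L\subset L(\Fp)\subset L$, each successive minimum of $L(\Fp)$ lies between that of $L$ and $q^d$ times it. The non-zero values of the norm lie in at most $r$ cosets of $q^\BZ$. Hence the lattices $L(\Fp)$ fall into at most $(rd+r)^r$ isometry classes.

By Lemmas \ref{Height} and \ref{Primes} there are at least $q^d/(rd)-O(dq^{d/2})$ such primes $\Fp$. If $c$ is large, then so is $d$, and this number exceeds $(rd+r)^r(r+1)q^{d/2}$. Proposition \ref{Branches} now yields good primes $\Fp\neq\Fq$ of degree $d$ and an isometry $\gamma\in\GL(V)$ with
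\[
\gamma L(\Fq)=L(\Fp),\qquad\Xi\gamma=\Xi.
\]

\medskip\noindent{\bf Step 5: the shape of $\gamma$.}
As $\omega$ and $\omega\gamma$ are $F$-linear, so is $\gamma$. If $Q$ generates $\Fq$, then $Qv\in L(\Fq)$, so $\gamma(Qv)$ is an element of $L$ of norm $q^d\|v\|$. By (\ref{Gap}),
\[
\gamma v=\lambda v\qquad\text{with $\lambda\in F$ and $|\lambda|=1$.}
\]
The lattices $L$, $L(\Fp)$ and $L(\Fq)$ have the same image in $V/Fv$. The map induced by $\gamma$ on $V/Fv$ preserves this lattice and the quotient norm, so it has finite order. But $\det_K\gamma$ generates the fractional ideal $\Fp\Fq^{-1}\neq A$. Hence $\lambda$ has infinite order.

Replace $\gamma$ by a power which acts trivially on $V/Fv$, and $\lambda$ by the same power. Then $V=Fv\oplus\ker(\gamma-1)$, so $\gamma=\diag(\lambda,1,\ldots,1)$ in a suitable $F$-basis. For all $k\geq0$ we have $\pi_L(\omega\gamma^k)\in\pi_L(\Xi)\subset X$. By Proposition \ref{Line}, $Z(F,L)\subset X$.
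\end{proof}

\subsection{Zariski closures of CM points}\label{Final}

\begin{proof}[Proof of Theorem \ref{Main}]
The map $M_A^r(\CK)\to M_A^r(1)$ is finite, so we may assume that $X\subset M_A^r(1)$.

Suppose that $X$ is special, attached to $(E,L)$ with $\dim_EV=n$. Adjoining to $E$ an $n$th root of a uniformiser at $\infty$ gives an imaginary field $E'$ of degree $n$ over $E$. Any $E$-basis of $E'$ is a point of $\Psi_E(V)$ whose image is a CM point. These images are Zariski-dense in $X$ by Lemma \ref{Torus}.

Conversely, suppose that the CM points of $X$ are Zariski-dense. First let $A=\BF_q[T]$, and view $X$ as an irreducible cone in $M$. CM points are defined over $\bar K$ by Proposition \ref{Galois}, hence so is $X$. The union $X^*$ of its finitely many conjugates over $K$ is a $K$-cone. We apply Theorem \ref{Enlarge} repeatedly, noting that $Z(E,L)\subset Z(F,L)$ and that the field shrinks each time. It follows that every CM point of $X$ lies in some $Z(E,L)\subset X^*$ with $h(E,L)\leq c(1+\log_q\Deg X^*)$. There are finitely many such cones by Lemma \ref{Height}, so one of them contains $X$. It equals $X$, because $\dim X^*=\dim X$.

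Now let $A$ be arbitrary. Choose a non-constant $T\in A$ and put $r'=r[K:\BF_q(T)]$. Restriction of scalars is a morphism $\iota:M_A^r(1)\to M_{\BF_q[T]}^{r'}(1)$. It leaves lattices unchanged, so it is injective and preserves CM points. By the first case, the closure of $\iota(X)$ is given by a cone $Z(E,L)$. The sets $S_a$ with $0\neq a\in A$ are closed, so $\eta(L)$ is an $A$-module for every $\eta\in\Psi_E(V)$. Choosing $\eta$ with coordinates linearly independent over $\bar K$, we find that $K\subset E$ and $AL\subset L$.

Thus $(E,L)$ defines a special subvariety $Z\subset M_A^r(1)$. The constructible sets $\iota(X)$ and $\iota(Z)$ have the same closure, so they share a dense open subset of it. Since $\iota$ is injective, $X=Z$.
\end{proof}

\begin{Rem}
The constant $c(q,r)$ can be computed from the proof. So the maximal special cones in a $K$-cone $X$ belong to a finite list which depends, effectively, only on $q$, $r$ and $\Deg X$.
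\end{Rem}

\end{document}
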